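# Semicontinuity of entropy and the growth of periodic orbits in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ denote metric entropy and $\lambda^+$ the integrated sum of the positive Lyapunov exponents. We prove that $h+\lambda^+/(r-1)$ is upper semicontinuous for $C^r$ maps, for every $r>1$ and in every dimension. Non-compact phase spaces and singularities are allowed under a uniform integrability condition. On closed manifolds we settle the quantitative conjectures of Downarowicz–Newhouse and Burguet. The same estimate counts periodic orbits. We show that almost every $C^r$ diffeomorphism has at most exponentially many periodic points. For almost every analytic diffeomorphism their growth rate is at most the topological entropy, with equality on surfaces.

## 1. Introduction

### Previous results

**Semicontinuity.** Iommi, Todd and Velozo [ITV1, ITV2] proved that entropy is upper semicontinuous for countable Markov shifts of finite entropy. They noted the difficulty of passing this to the systems that such shifts code. For smooth non-compact or singular systems there are results for special classes, such as geodesic flows [Ve] and meromorphic maps [dT].

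On closed manifolds, entropy is upper semicontinuous for $C^\infty$ maps [Yo, Ne], but not in finite smoothness. For $C^r$ maps in dimension $d$, Downarowicz and Newhouse [DN, Conjecture 1.2] conjectured that
$$h_{\rm sex}(f)\le \frac{r}{r-1}\,dR(f),\qquad R(f)=\lim_n\tfrac1n\log^+\|Df^n\|_\infty .$$
Here $h_{\rm sex}$ is the infimum of the entropies of extensions by subshifts on finite alphabets. Burguet [Bu2] conjectured, more precisely, that the function $\lambda^+/(r-1)$ compensates for the failure of semicontinuity.

These conjectures were known in dimension one [DM], on surfaces [Bu2, Bu3], and for three-dimensional diffeomorphisms [BL]. Recently Luo and Yang [LY] proved them in all dimensions for $r\le2$. Their bound does not improve as $r$ increases beyond $2$.

**Periodic points.** The entropy of a Markov shift is defined by counting periodic orbits. For smooth maps, the relation between the two is an old problem. At most exponential growth of $\#\mathrm{Fix}(f^n)$ holds for a dense set of maps [AM], but superexponential growth is locally Baire generic [Kal].

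Bowen [Bo] asked whether the growth rate typically equals $h_{\rm top}$, and Arnold asked whether the growth is almost always at most exponential (see [KH]). For Baire generic finite-parameter $C^r$ families the answer is no [Be]. In the sense of prevalence, the best bound I know is $\exp(Cn^{1+\delta})$, due to Kaloshin and Hunt [KH].

For periodic points with exponents bounded away from zero, Burguet [Bu4] proved that the growth rate is at most $h_{\rm top}$ for $C^\infty$ interval maps and surface diffeomorphisms. See [LT] for finer asymptotics on surfaces.

### New results

Fix $1<r<\infty$ and let $\ell$ be the largest integer less than $r$. Let $[g]_r$ be the maximum of the sup norms of $Dg,\dots,D^\ell g$ and the $(r-\ell)$-Hölder constant of $D^\ell g$. For $w\ge1$, call a map $g$ between open subsets of $\mathbb R^d$ **$w$-regular at $x$** if it is defined on $B(x,e^{-w})$ and $[g]_r\le e^w$ there.

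Let $M$ be a complete Riemannian $d$-manifold of bounded geometry: the injectivity radius is positive and each covariant derivative of the curvature is bounded. Scale the metric so that normal charts of radius $10$ exist and have uniformly smooth transition maps.

Let $U\subset M$ be open and $f:U\to M$. A **$C^r$ weight** is a Borel function $w:U\to[1,\infty)$ such that $f$, read in normal charts centred at $x$ and $f(x)$, is $w(x)$-regular at $0$ for every $x\in U$. A $C^r$ map of a closed manifold has a constant weight.

**Theorem A.** *Let $\mu_k$ and $\mu$ be invariant probability measures on $U$ with $\mu_k\to\mu$ weakly. Suppose that $f$ has a $C^r$ weight with $\sup_k\int_{w>K}w\,d\mu_k\to0$ as $K\to\infty$. Then*
$$\limsup_k\Big(h(\mu_k)+\frac{\lambda^+(\mu_k)}{r-1}\Big)\le h(\mu)+\frac{\lambda^+(\mu)}{r-1}.$$
*If such a weight exists for every $r$, then $\limsup_k h(\mu_k)\le h(\mu)$.*

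No ergodicity, invertibility or hyperbolicity is assumed. The integrability hypothesis cannot be dropped: the infinite-entropy example of [ITV1] transfers to the Gauss map.

**Theorem B.** *Every $C^r$ map of a closed manifold has a symbolic extension in which the largest entropy of a lift of any invariant measure $\mu$ is $h(\mu)+\lambda^+(\mu)/(r-1)$. In particular,*
$$h_{\rm sex}(f)\le h_{\rm top}(f)+\frac{dR(f)}{r-1}\le\frac r{r-1}\,dR(f).$$

As usual, a non-surjective map is first restricted to $\bigcap_n f^n(M)$. The bound is already sharp in dimension one [Bu1].

For $x\in\mathrm{Fix}(f^n)$ put $J_n(x)=|\det(I-D_xf^n)|$. A map of an analytic manifold is **Gevrey** if $\|D^kf\|\le C^k(k!)^s$ in analytic charts, for some $C,s\ge1$ and all $k\ge1$. Analytic maps are Gevrey.

**Theorem C.** *Let $f$ be a map of a closed manifold. For $n$ in an infinite set, let $P_n\subset\mathrm{Fix}(f^n)$ be non-empty finite invariant sets whose uniform probability measures $\mu_n$ converge to $\mu$.*

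1. *If $f$ is $C^r$ and $J_n\ge e^{an}$ on $P_n$ for some $a\in\mathbb R$, then*
$$\limsup_n\tfrac1n\log\#P_n\le h(\mu)+\frac{\lambda^+(\mu)-a}{r-1}.$$
2. *If $f$ is Gevrey and $J_n\ge\exp(-n^K)$ on $P_n$ for some $K$, then $\limsup_n\frac1n\log\#P_n\le h(\mu)$.*

Thus, for every $C^\infty$ map in every dimension, periodic points with $J_n\ge e^{-Kn}$ grow at rate at most $h_{\rm top}$. These include, for large $n$, all points with exponents bounded away from zero. Whenever that rate is attained, the limiting distributions are measures of maximal entropy.

To define "almost every", realise the closed manifold $M$ as an analytic submanifold of $[-\frac12,\frac12]^N$, with nearest-point retraction $\pi$. Given a diffeomorphism $f_0$ and functions $\phi_\iota$ on $\mathbb R^N$, put
$$f_a=\pi\circ\Big(f_0+c_0\sum_\iota a_\iota\phi_\iota\Big),$$
where the $a_\iota$ are independent and uniform in $[-1,1]^N$. We use two families of functions.

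* The **analytic probe** consists of all monomials.
* The **$C^r$ probe** consists of the functions $2^{-k(r+1)}\chi_j(2^kx-z)$, for $k\ge0$, $z\in\mathbb Z^N$ and $0\le j\le N$. Here $\chi_0$ is smooth, equals $1$ on $[-1,1]^N$ and is supported in $[-2,2]^N$, and $\chi_j(x)=x_j\chi_0(x)$ for $j\ge1$.

The series are uniformly analytic and uniformly $C^r$, respectively. Fix any $c_0>0$ small enough that all $f_a$ are diffeomorphisms with uniformly bounded $Df_a^{-1}$.

**Theorem D.**

1. *Let $f_0$ be $C^r$ and use the $C^r$ probe. There is $K$ such that, for almost every $a$ and all large $n$, we have $J_n\ge e^{-Kn}$ on $\mathrm{Fix}(f_a^n)$ and*
$$\#\mathrm{Fix}(f_a^n)\le e^{Kn}.$$
2. *Let $f_0$ be analytic or Gevrey and use the analytic probe. For almost every $a$,*
$$\limsup_n\tfrac1n\log^+\#\mathrm{Fix}(f_a^n)\le h_{\rm top}(f_a),$$
*with equality if $\dim M=2$.*

This answers the prevalence form of Arnold's question in the $C^r$, Gevrey and analytic categories. It answers the prevalence form of Bowen's question for Gevrey and analytic surface diffeomorphisms. I do not settle prevalence in the space of all $C^\infty$ diffeomorphisms.

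### Method and credit

Luo and Yang [LY] use the small singular values of the linearised orbit operator, and Step 4 of Section 3 is a version of their determinant estimate. Their covering argument uses linear approximation, which confines it to $r\le2$.

We replace it by a polynomial covering lemma in the style of Vitushkin and Yomdin [YC], with explicit dependence on the number of variables. As in [Yo], we apply it to iterates, but their length grows as the scale shrinks. This makes the algebraic losses summable over all scales, and it works for closed orbits too.

The nets and interpolation in Section 6 follow [KH]. Lemma 6 is a quantitative relative of an argument of Shub and Sullivan [SS].

The letter $C$ denotes constants that may change from line to line. Bézout's bound is used in this form: $m$ polynomials of degree at most $k$ in $m$ variables have at most $k^m$ nondegenerate common zeros.

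## 2. Two lemmas

For a linear map $L$ put $\psi(L)=\frac12\log\det(I+L^TL)\ge0$. This is the logarithm of the Hilbert–Schmidt norm of $L$ on the full exterior algebra, so it is subadditive under composition. With $\psi_q(x)=\psi(D_xf^q)$, the Oseledets and Kingman theorems give
$$\lambda^+(\nu)=\lim_q\frac1q\int\psi_q\,d\nu=\inf_q\frac1q\int\psi_q\,d\nu\tag{1}$$
whenever $\psi_1$ is integrable.

Let $\mathcal N(L,s)$ be the number of eigenvalues of $L^TL$ that are at most $s^2$. Equivalently, it is the largest dimension of a subspace on which $|Lv|\le s|v|$.

**Lemma 1.** *There is $c=c(d,r)\ge1$ with the following property. If $g_i$ is $w_i$-regular at $x_i$ and $x_{i+1}=g_i(x_i)$ for $0\le i<n$, then $g_{n-1}\circ\dots\circ g_0$ is $c\sum_i w_i$-regular at $x_0$.*

*Proof.* The balls $B(x_i,e^{-(w_i+\dots+w_{n-1})})$ are mapped each into the next. On these balls the chain rule gives $[u\circ g]_r\le C[u]_r\max(1,[g]_r)^r$. Apply this with $u=g_{n-1}\circ\dots\circ g_{i+1}$ and $g=g_i$, for decreasing $i$. ∎

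**Lemma 2.** *Let $p:\mathbb R^m\to\mathbb R^m$ be polynomial of degree at most $\ell$, and let $0<\tau\le1$. Let $Z$ be a set of points $u$ with*
$$|u|_\infty<1,\qquad |p(u)|_\infty<1,\qquad \mathcal N(Dp(u),1/\tau)\le k,$$
*whose mutual sup-distances exceed $\tau$. Then $\#Z\le(128m\ell)^m\tau^{-k}$.*

*Proof.* The set $Z$ is finite. Choose $\lambda>1/\tau$ such that no $Dp(u)$ with $u\in Z$ has a singular value in $(1/\tau,\lambda]$. Put $E=Dp^TDp-\lambda^2I$.

Let $\Omega\supset Z$ be the open set on which $|u|_\infty<1$, $|p|_\infty<1$, and $E$ is invertible with at most $k$ negative eigenvalues. The polynomial
$$G=\det E\,\prod_j(1-u_j^2)(1-p_j^2)$$
has degree at most $4m\ell$. It vanishes on $\partial\Omega$ and nowhere in $\Omega$. So $\varphi(u)=-\log|G(u)|-a\cdot u$ tends to $+\infty$ at $\partial\Omega$.

By Sard's theorem, choose $a\in\mathbb R^m$ so that, for every $I\subset\{1,\dots,m\}$, the set
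$$S_I=\{u\in\Omega:\partial_j\varphi(u)=0\text{ for all }j\notin I\}$$
is cut out transversally. It is a manifold of dimension $i=|I|$, defined in $\Omega$ by the polynomials $\partial_jG+a_jG$, $j\notin I$.

*The volume of $S_I$.* Consider $\Phi(u)=(u,p(u))\in(-1,1)^{2m}$, restricted to $S_I$. By Bézout, any $i$ coordinates of $\Phi$ take each value at no more than $(4m\ell)^m$ regular points. The area formula and the Cauchy–Binet formula give
$$\int_{S_I}\operatorname{Jac}\Phi\le\binom{2m}{i}2^i(4m\ell)^m\le(32m\ell)^m .$$
All singular values of $D\Phi$ on $T_uS_I$ are at least $1$, and at most $k$ of them are less than $1/\tau$. Hence $\operatorname{Jac}\Phi\ge\tau^{k-i}$, and
$$\operatorname{vol}_i(S_I)\le(32m\ell)^m\tau^{i-k}.$$
For $i=0$, volume means cardinality.

*Counting cubes.* Take the closed cubes of the grid $\theta+\tau\mathbb Z^m$. Each contains at most one point of $Z$. If a cube $Q$ meets $\Omega$, then $\varphi$ attains its minimum on $Q\cap\Omega$ at some point $u$. This point lies in $S_I$, where $I=\{j:u_j\in\theta_j+\tau\mathbb Z\}$. A point belongs to at most $2^m$ cubes, so
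$$\#Z\le2^m\sum_I\#\{u\in S_I:u_I\in\theta_I+\tau\mathbb Z^I\}.$$
Average over $\theta\in[0,\tau)^m$. By the area formula, the term indexed by $I$ has average at most $\tau^{-|I|}\operatorname{vol}_{|I|}(S_I)$. Summing over the $2^m$ sets $I$ proves the lemma. ∎

## 3. The main estimate

Fix $n\ge2$, maps $g_0,\dots,g_{n-1}$ between open subsets of $\mathbb R^d$, and numbers $w_i\ge1$. An **orbit** is a sequence $x=(x_0,\dots,x_n)$ such that $g_i$ is $w_i$-regular at $x_i$ and $x_{i+1}=g_i(x_i)$. It is **closed** if $x_n=x_0$. The distance between orbits is $\max_i|x_i-y_i|$.

Put $L_i=Dg_i(x_i)$, $L=L_{n-1}\cdots L_0$, and
$$\Delta(x)=\sum_i\psi(L_i)-\psi(L),\qquad \Delta^\circ(x)=\sum_i\psi(L_i)-\log|\det(I-L)|.$$

**Proposition 3.** *For $\varepsilon>0$ there is $C=C(d,r,\varepsilon)$ with the following property. Let $C\le T\le T'$, let $Z$ be a Borel set of orbits of diameter at most $e^{-T}$, and let $\nu$ be a probability measure on $Z$. Put*
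$$\mathcal E=C\sum_iw_i\big(T^{-1/2}+\mathbf 1_{w_i>T/C}\big).$$

*(a) There is a finite Borel partition $\mathcal Z$ of $Z$ into sets of diameter at most $e^{-T'}$ with*
$$H_\nu(\mathcal Z)\le\frac{1+\varepsilon}{r-1}\int\Delta\,d\nu+\mathcal E+CT'.$$

*(b) If all orbits in $Z$ are closed and satisfy $\det(I-L)\ne0$, there is such a partition with*
$$H_\nu(\mathcal Z)\le\frac{1+\varepsilon}{r-1}\int\Delta^\circ\,d\nu+\mathcal E+C\log T'.$$

*Proof.* Define
$$A_xv=(v_{i+1}-L_iv_i)_{0\le i<n}.$$
In case (a), $v=(v_0,\dots,v_n)$. In case (b), $v$ is indexed by $\mathbb Z/n$. The operator $A_x$ is onto. Its kernel has dimension $d$ in case (a) and $0$ in case (b).

Choose $0<\eta<1/10$ so small that
$$\beta:=r-1-2\eta>0,\qquad\frac{(1+2\eta)(1+\eta)}{(1-\eta)\beta}\le\frac{1+\varepsilon}{r-1}.$$
Put $W=\sum_i w_i$. At scale $t$, call an index $i$ *wild* if $cw_i>\eta^2t$, with $c$ from Lemma 1.

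**Claim.** For $t\ge C$, every Borel set $Y\subset Z$ of diameter at most $e^{-t}$ has a finite Borel partition into sets of diameter at most $e^{-(1+\eta)t}$ whose entropy, for any probability measure $\nu'$ on $Y$, is at most
$$(\eta+2\eta^2)\,t\int\mathcal N(A_x,e^{-\beta t})\,d\nu'(x)+C\big(1+Wt^{-1/2}+t\,\#\{\text{wild }i\}\big).\tag{2}$$

Steps 1 and 2 prove the claim.

**Step 1: a polynomial model.** Fix $z\in Y$ and put
$$\rho=e^{-t},\qquad\kappa=\rho^{r-1-\eta^2},\qquad\tau=\rho^{\eta+2\eta^2}.$$
Cut $\{0,\dots,n-1\}$ into consecutive blocks $[n_l,n_{l+1})$, $0\le l<B$. Each wild index forms its own block. The other blocks are formed greedily, subject to $c\sum w_i\le\eta^2t$. Any two consecutive blocks have total weight greater than $\eta^2t/c$, so
$$B-1\le CW/t.\tag{3}$$

Let $G_l$ be the composition of the maps in block $l$. If the block is not wild, then $G_l$ and its initial partial compositions are $\eta^2t$-regular at $z_{n_l}$. The degree $\ell$ Taylor polynomial $P_l$ of $G_l$ at $z_{n_l}$ then satisfies
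$$|G_l-P_l|\le\rho\kappa,\qquad\|DG_l-DP_l\|\le\kappa\qquad\text{on }\overline B(z_{n_l},\rho).$$

Let $b=\lceil\sqrt t\,\rceil$. *Discard* the wild blocks and the blocks with $b\mid l+1$. Introduce the variables $u_l(x)=(x_{n_l}-z_{n_l})/(2\rho)$, where $0\le l\le B$ in case (a) and $l\in\mathbb Z/B$ in case (b). For each retained block put
$$p_l(u)=\frac{z_{n_{l+1}}+2\rho u_{l+1}-P_l(z_{n_l}+2\rho u_l)}{2\rho\kappa}.$$
For $x\in Y$, both $u(x)$ and $p(u(x))$ have sup norm at most $1/2$. We also have
$$\mathcal N\big(Dp(u(x)),1/\tau\big)\le\mathcal N(A_x,\rho^\beta)+d\,\#\{\text{discarded blocks}\}.\tag{4}$$

To see this, take a subspace on which $|Dp\,v|\le|v|/\tau$. Impose the equation $v_{l+1}=DG_l(x_{n_l})v_l$ for each discarded block. This costs at most $d$ dimensions per block. Extend each remaining $v$ to a vector $\tilde v$ indexed by all times, by putting $\tilde v_{n_l}=v_l$ and following the maps $L_i$ inside the blocks. Then $|\tilde v|\ge|v|$ and, for large $t$,
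$$|A_x\tilde v|\le(\kappa/\tau+\kappa)|v|\le2\rho^{r-1-\eta-3\eta^2}|\tilde v|\le\rho^\beta|\tilde v|.$$
This proves (4).

**Step 2: covering.** The polynomial $p_l$ involves only $u_l$ and $u_{l+1}$. Because of the discarded blocks, $p$ is a direct product of polynomial maps. Each factor has $m\le d\min(2b,B+1)$ scalar variables and at most $m$ components. Pad it with zero components if necessary.

For each factor $p'$, first partition $Y$ according to the value $k\in\{0,\dots,m\}$ of $\mathcal N(Dp',1/\tau)$ at $u(x)$. Apply Lemma 2 to a maximal $\tau$-separated set in the variables of that factor. It splits the part with value $k$ into at most $(128m\ell)^m\tau^{-k}$ Borel pieces, on which these variables have sup-diameter at most $2\tau$. The entropy of this partition is at most
$$\log(m+1)+m\log(128m\ell)+\log(1/\tau)\int k\,d\nu'.$$

Take the join over all factors. Its atoms have diameter at most $4\sqrt d\,\rho\tau$ at the times $n_l$. At all times, their diameter is therefore at most $4\sqrt d\,\rho\tau\rho^{-\eta^2}\le\rho^{1+\eta}$.

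The numbers $k$ add up to the left side of (4). The other terms add up to at most $C$ if $B=1$. If $B\ge2$, they add up to at most $CW(\log t)/t$ by (3). Finally,
$$\lfloor B/b\rfloor\le2(B-1)/b\le CWt^{-3/2}.$$
Since $\log(1/\tau)=(\eta+2\eta^2)t$, this proves (2).

**Step 3: summing over scales.** Apply the claim successively, inside each atom, at the scales $t_j=(1+\eta)^jT<T'$. Add the conditional entropies. There are at most $C\log T'$ scales. By summing geometric series, the last terms in (2) contribute at most $\mathcal E+C\log T'$.

In the first terms of (2), the kernel of $A_x$ contributes at most $CT'$ in case (a), and nothing in case (b). A nonzero singular value $s$ contributes only at scales $t_j\le\beta^{-1}\log(1/s)$. So it contributes nothing unless $s\le e^{-\beta T}$, and then at most
$$\frac{(1+2\eta)(1+\eta)}\beta\log\frac1s.\tag{5}$$

**Step 4: determinants.** Write $A=A_x$. The diagonal blocks of $AA^T$ are $I+L_iL_i^T$. Fischer's determinant inequality gives, for $\sigma\ge0$,
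$$\tfrac12\log\det(AA^T+\sigma^2I)\le\sum_i\psi(L_i)+nd\sigma^2.$$

In case (b), block elimination gives $|\det A|=|\det(I-L)|$. In case (a), unipotent row operations reduce $A$ to $(-V\mid I)$, where $Vv_0=(L_0v_0,L_1L_0v_0,\dots,Lv_0)$. Hence
$$\det AA^T=\det(I+V^TV)\ge\det(I+L^TL).$$

Write $\Delta_*$ for $\Delta$ or $\Delta^\circ$, according to the case. Summing over the nonzero singular values of $A$, we obtain
$$\sum_s\tfrac12\log(1+\sigma^2/s^2)\le\Delta_*+nd\sigma^2 .$$
In particular, $\Delta_*\ge0$.

Take $\sigma=e^{-\eta\beta T}$. If $s\le e^{-\beta T}$, then $\log(\sigma/s)\ge(1-\eta)\log(1/s)$. The contributions (5) therefore total at most $\frac{1+\varepsilon}{r-1}(\Delta_*+nd\sigma^2)$. The term $nd\sigma^2\le CWT^{-1/2}$ is absorbed into $\mathcal E$. ∎

## 4. Proofs of Theorems A and B

Write $\mathcal P^n=\bigvee_{i=0}^{n-1}f^{-i}\mathcal P$.

**Proposition 4.** *Let $\mathcal K$ be a tight family of invariant probability measures on $U$ for which a $C^r$ weight $w$ is uniformly integrable. Let $\mu$ be a probability measure on $M$, let $q\ge1$, and let $\varepsilon>0$. There is a finite partition $\mathcal P$ of $M$ with $\mu(\partial\mathcal P)=0$ such that every $\nu\in\mathcal K$ satisfies*
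$$h(\nu)+\frac{\lambda^+(\nu)}{r-1}\le h(\nu,\mathcal P)+\frac1{(r-1)q}\int\psi_q\,d\nu+\varepsilon.\tag{6}$$
*If $U=M$ is a closed manifold, then (6) holds for every finite Borel partition of sufficiently small diameter.*

*Proof.* By Lemma 1, $f^q$ has the uniformly integrable weight $c\sum_{i<q}w\circ f^i$. Also $h_\nu(f^q,\mathcal P)\le qh_\nu(f,\mathcal P)$. So it suffices to treat $q=1$, and to obtain an error $O(\varepsilon)$ uniformly on $\mathcal K$.

*Weights.* Let $\bar w=\max(K,\lceil w\rceil)$ with $K$ an integer, and let $\mathcal W$ be the partition by the values of $\bar w$. A non-negative integer variable with mean $y$ has entropy at most $(1+y)\log(1+y)-y\log y$. Applying this to $\bar w-K$, fix $K$ so that $H_\nu(\mathcal W)\le\varepsilon$ on $\mathcal K$.

*Charts.* Let $\mathcal Q$ be a countable partition of diameter at most $\rho=e^{-T}/2$. Attach to each atom a normal chart centred in it. Each atom of $\mathcal Q^{n+1}\vee\mathcal W^n$ gives a set of orbits as in Section 3. Here $g_i$ is $f$ read in the charts, $w_i=C\bar w(f^ix)$, and the diameter is at most $e^{-T}$.

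The charts distort norms by factors $1+O(\rho)$ on the atoms. By this and uniform integrability, we can fix $T$ so that, for all $\nu\in\mathcal K$,
$$\int\mathcal E\,d\nu\le\varepsilon n,\qquad\int\Delta\,d\nu\le n\int\psi_1\,d\nu-\int\psi_n\,d\nu+\varepsilon n.\tag{7}$$

*The finite partition.* If $M$ is closed, take $\mathcal P=\mathcal Q$ finite. Otherwise, take a maximal $\rho/4$-separated set, and balls around its points with radii in $(\rho/4,\rho/2)$ and $\mu$-null boundaries. Make these balls disjoint in order to get $\mathcal Q$. Any ball of radius $\rho$ meets a bounded number of atoms.

Let $\mathcal P$ consist of finitely many atoms of $\mathcal Q$ and their complement $P_\infty$. For $Q\in\mathcal Q$, the set $Q\cap\{\bar w=k\}$ is covered by $Ce^{dk}$ balls of radius $\rho e^{-k}$ centred in it. Each of these is mapped into a ball of radius $\rho$. Hence
$$H_\nu(f^{-1}\mathcal Q\mid\mathcal Q\vee\mathcal W\vee f^{-1}\mathcal P)\le C\int_{f^{-1}P_\infty}\bar w\,d\nu .$$
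By invariance, tightness and uniform integrability, we can choose $\mathcal P$ so that this is at most $\varepsilon$ on $\mathcal K$.

*Entropy.* Fix $\nu\in\mathcal K$ and a finite partition $\mathcal R$ with $\nu(\partial\mathcal R)=0$. Such partitions suffice to compute $h(\nu)$. Refine each atom of $\mathcal Q^{n+1}\vee\mathcal W^n$ by Proposition 3(a), obtaining a partition $\mathcal Z$.

The atom of $\mathcal Z$ containing $x$ determines the atom of $\mathcal R$ containing $f^ix$, unless $f^ix$ is within $2e^{-T'}$ of $\partial\mathcal R$. By Fano's inequality, a large $T'$ independent of $n$ gives $H_\nu(\mathcal R^n\mid\mathcal Z)\le\varepsilon n$. Therefore, by (1) and (7),
$$\begin{aligned}H_\nu(\mathcal R^n\mid\mathcal Q)&\le H_\nu(\mathcal P^{n+1})+H_\nu(\mathcal W^n)+H_\nu(\mathcal Q^{n+1}\mid\mathcal Q\vee\mathcal P^{n+1}\vee\mathcal W^n)\\&\qquad+H_\nu(\mathcal Z\mid\mathcal Q^{n+1}\vee\mathcal W^n)+H_\nu(\mathcal R^n\mid\mathcal Z)\\&\le H_\nu(\mathcal P^{n+1})+n\frac{1+\varepsilon}{r-1}\Big(\int\psi_1\,d\nu-\lambda^+(\nu)+\varepsilon\Big)+4\varepsilon n+CT'.\end{aligned}$$

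The conditioning on $\mathcal Q$ is harmless even if $H_\nu(\mathcal Q)=\infty$. Indeed, merge all but finitely many atoms of $\mathcal Q$ into a set of measure at most $\delta$, obtaining a finite partition $\mathcal Q'$. Then
$$H_\nu(\mathcal R^n)\le H_\nu(\mathcal Q')+H_\nu(\mathcal R^n\mid\mathcal Q)+\delta n\log\#\mathcal R.$$
Divide by $n$, let $n\to\infty$ and then $\delta\to0$, and take the supremum over $\mathcal R$. Since $\int\psi_1\,d\nu$ is bounded on $\mathcal K$, the proposition follows. ∎

**Proof of Theorem A.** The family $\mathcal K=\{\mu_k\}$ is tight. Each $f^i$ is continuous on an open set of full $\mu$-measure, so $H_{\mu_k}(\mathcal P^n)\to H_\mu(\mathcal P^n)$ for every $n$. Consequently,
$$\limsup_kh(\mu_k,\mathcal P)\le h(\mu,\mathcal P)\le h(\mu).$$
The function $\psi_q$ is continuous $\mu$-almost everywhere and is bounded by $C\sum_{i<q}w\circ f^i$. Thus $\int\psi_q\,d\mu_k\to\int\psi_q\,d\mu<\infty$.

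Pass to the limit in (6), then let $\varepsilon\to0$ and $q\to\infty$. For the last assertion, use $\lambda^+(\mu_k)\ge0$ and let $r\to\infty$. ∎

**Proof of Theorem B.** We use the following form of the symbolic extension entropy theorem [BD, Do1]. For non-invertible maps, see [Do2, Chapter 9] and [Bu3, Theorem 3].

Let $f$ be a continuous surjection of finite entropy on a compact metric space $X$. Take increasing finite families of continuous functions $X\to[0,1]$ whose graphs cut $X\times[0,1]$ into partitions $\mathcal A_k$ with diameters tending to zero. The functions
$$h_k(\nu)=h_{\nu\times\mathrm{Leb}}(f\times\mathrm{id},\mathcal A_k)$$
form an entropy structure. Suppose that $g\ge0$ is bounded, affine and upper semicontinuous, and that
$$\lim_k\limsup_{\nu\to\mu}(g+h-h_k)(\nu)\le g(\mu)\quad\text{for all }\mu.\tag{8}$$
Then there is a symbolic extension in which the largest entropy above each $\mu$ is $h(\mu)+g(\mu)$.

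By (1), $g=\lambda^+/(r-1)$ is bounded, affine and upper semicontinuous. Apply (6) to $f\times\mathrm{id}$ on $M\times\mathbb R/\mathbb Z$ and the measures $\nu\times\mathrm{Leb}$. This product leaves $h$ and $\lambda^+$ unchanged and adds $\frac12\log2$ to $\psi_q$. So the left side of (8) is at most
$$\frac1{(r-1)q}\Big(\int\psi_q\,d\mu+\tfrac12\log2\Big)+\varepsilon$$
for all $q$ and $\varepsilon$. This proves (8). The bounds on $h_{\rm sex}$ follow from the variational principle and Ruelle's inequality, which gives $h\le\lambda^+\le dR(f)$. ∎

## 5. Proof of Theorem C

Put $\alpha=\min(1,r-1)$. At a fixed point $x$ of $f^n$, the map $f^n$ is $Cn$-regular, and $\|(I-D_xf^n)^{-1}\|\le e^{Cn}/J_n(x)$. Another fixed point $y$ at distance $\delta<e^{-Cn}$ satisfies $|(I-D_xf^n)(y-x)|\le e^{Cn}\delta^{1+\alpha}$. Hence, for a constant $C'=C'(f,a)$,
$$\text{fixed points of $f^n$ with $J_n\ge e^{an}$ are $e^{-C'n}$-separated.}\tag{9}$$
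In particular, there are at most exponentially many of them.

**Part 1.** Fix $q$ and $\varepsilon$. Write $f^n$ as a composition of copies of $f^q$ followed by one $f^{q'}$, with $1\le q'\le q$. Let $\mathcal P$ be a finite partition of small diameter with $\mu(\partial\mathcal P)=0$.

In charts as in Section 4, the points of $P_n$ in one atom of $\mathcal P^n$ give closed orbits of this sequence of maps. The weights are bounded independently of $n$. If $\mathcal P$ is fine enough, then $\mathcal E\le\varepsilon n$ and, by invariance of $\mu_n$,
$$\int\Delta^\circ\,d\mu_n\le\frac nq\int\psi_q\,d\mu_n-an+\varepsilon n+O(1).$$
Apply Proposition 3(b) with $T'=(C'+1)n$. By (9), the atoms are single points. Thus
$$\log\#P_n\le H_{\mu_n}(\mathcal P^n)+n\frac{1+\varepsilon}{r-1}\Big(\frac1q\int\psi_q\,d\mu_n-a+\varepsilon\Big)+\varepsilon n+O(\log n).$$
Invariance and subadditivity give $\limsup_n\frac1nH_{\mu_n}(\mathcal P^n)\le h(\mu,\mathcal P)$. Divide by $n$, and let $n\to\infty$, then $\varepsilon\to0$, then $q\to\infty$.

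**Part 2.** Use an analytic metric, and assume without loss of generality that $K\ge3$ is an integer. Repeat the argument with $q=1$ and any $r$, now using Proposition 3(a) with $T'=\sqrt n$. This gives a partition of $P_n$ of entropy at most
$$n\Big(h(\mu)+\frac{1+\varepsilon}{r-1}(\max\psi_1+\varepsilon)+\varepsilon+o(1)\Big).$$
Its atoms have orbit diameter at most $e^{-\sqrt n}$. Since $r$ and $\varepsilon$ are arbitrary, it suffices to show that each atom $Z$ has at most $e^{o(n)}$ points, uniformly.

Put $m=n^K$ and $\gamma=e^{-m}$. The chart maps satisfy $\|D^kg_i\|/k!\le\Lambda^k$ for $1\le k\le m+1$, with $1\le\Lambda\le n^C$. If two maps satisfy such bounds with constants $\Lambda_1,\Lambda_2\ge1$, Faà di Bruno's formula bounds the corresponding quantity for their composition by
$$\sum_{j=1}^k\binom{k-1}{j-1}\Lambda_1^j\Lambda_2^k\le(2\Lambda_1\Lambda_2)^k.$$
Cut time into $B=O(n^{3/4})$ blocks of length at most $n^{1/4}$. For large $n$, the block maps $G_l$ then satisfy $\|D^kG_l\|/k!\le e^{k\sqrt n/2}$ for $1\le k\le m+1$. This holds on the balls of radius $2e^{-\sqrt n}$ around a chosen orbit of $Z$.

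On the product of these balls define
$$F(y)=(y_{l+1}-G_l(y_l))_{l\in\mathbb Z/B}.$$
Its Taylor polynomial $\tilde F$ of degree $m$ at the centre satisfies $\|F-\tilde F\|_{C^1}\le\gamma^{10}$ for large $n$. Also $\|DF\|,\|D^2F\|\le e^n$.

Each orbit of $Z$ gives a zero $y$ of $F$ with $|\det DF(y)|=J_n\ge\gamma$. Hence $\|DF(y)^{-1}\|\le e^{ndB}/\gamma\le\gamma^{-2}$. On $B(y,\gamma^4)$, both $DF$ and $D\tilde F$ are within $\gamma^3$ of $DF(y)$. So $F$ is injective on this ball, and by the contraction principle $\tilde F$ has a nondegenerate zero within $2\gamma^8$ of $y$.

Different orbits therefore give different nondegenerate zeros of $\tilde F$. By Bézout,
$$\#Z\le m^{dB}=\exp O(n^{3/4}\log n).\qquad∎$$

## 6. Proof of Theorem D

Distances in $M$ are now Euclidean distances in $\mathbb R^N$. Constants $C$ depend only on the family $(f_a)$, and $n$ is large. We write $x_i=f_a^i(x)$, and take $\alpha=1$ in the Gevrey case.

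**Lemma 5.** *Let $0<\sigma\le e^{-n}$ and $\epsilon>0$. Put $\kappa=\sigma$ for the $C^r$ probe and $\kappa=\sigma^n$ for the analytic probe. Outside a set of parameters of probability at most $\kappa^{-C}\epsilon^{\alpha/d}$, there are no $x\in\mathrm{Fix}(f_a^n)$ and $p\mid n$ with*
$$|x_i-x_j|\ge\sigma\ \ (0\le i<j<p),\qquad|x_{lp}-x_0|\le\epsilon\ \ (\text{all }l),\qquad J_n(x)\le\epsilon.\tag{10}$$

*Proof.* We may assume that $\epsilon$ is less than a large fixed power of $\sigma$, since otherwise the bound is trivial. Note that $e^{Cn}\le\sigma^{-C}$.

*Discretisation.* Fix an $\epsilon$-net of $M$ with at most $C\epsilon^{-d}$ points. Suppose that (10) holds, and let $y$ be a net point within $\epsilon$ of $x$. In the normal chart at $y$, put
$$F(a)=(f_a^p(y),D_yf_a^p)\in\mathbb R^d\times\mathbb R^{d\times d}.$$
In this chart, $D_xf_a^n$ is a product of $n/p$ matrices. Each has norm at most $e^{Cp}$ and is within $e^{Cp}\epsilon^\alpha$ of $D_yf_a^p$. Hence the points $y_i=f_a^i(y)$ satisfy
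$$|y_i-y_j|\ge\sigma/2\ \ (0\le i<j<p),\qquad F(a)\in V,\tag{11}$$
where
$$V=\{(v,L):|v|\le\sigma^{-C}\epsilon,\ \|L\|\le\sigma^{-C},\ |\det(I-L^{n/p})|\le\sigma^{-C}\epsilon^\alpha\}.$$

If $|\det(I-L^k)|\le\delta$ with $\delta$ small, some eigenvalue $\lambda$ of $L$ satisfies $|1-\lambda^k|\le\delta^{1/d}$. It then lies within $2\delta^{1/d}$ of a $k$-th root of unity. On each line $\{L+uI:u\in\mathbb R\}$, this confines $u$ to a set of length at most $4dk\delta^{1/d}$. By Fubini,
$$\operatorname{Leb}(V)\le\sigma^{-C}\epsilon^{d+\alpha/d}.$$
It therefore suffices to show that, for fixed $y$ and $p$, the event (11) has probability at most $\kappa^{-C}\operatorname{Leb}(V)$.

*Active parameters.* We select at most $n^C$ scalar parameters and freeze the others.

For the analytic probe, select the coefficients of the monomials of degree at most $2n$.

For the $C^r$ probe, take the least $k$ with $2^{-k}<\sigma/(10\sqrt N)$. Split the event into at most $\sigma^{-C}$ parts according to a lattice point $z$ nearest to $2^ky_{p-1}$. On each part, select the coefficients with these indices $k,z$. The supports of the selected functions miss $y_0,\dots,y_{p-2}$. So, if the frozen values allow this part of the event to occur, then $y_{p-1}$ and $D_yf_a^{p-1}$ do not depend on the selected parameters. Thus $F$ is smooth in those parameters, even when $r$ is close to $1$.

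In both cases, at a parameter in the event, $F$ is defined within distance $\sigma^C$ in the selected parameters, and its $C^2$ norm there is at most $\sigma^{-C}$.

*Transversality.* Fix a parameter in the event, and prescribe an $\mathbb R^N$-valued $1$-jet of norm at most $1$ at $y_{p-1}$. Some combination of the selected functions, with coefficients at most $\kappa^{-C}$, has this jet and has zero $1$-jet at $y_0,\dots,y_{p-2}$. For the $C^r$ probe this is immediate. For the analytic probe, multiply $\prod_{i<p-1}|x-y_i|^2$ by a suitable affine map.

The retraction $\pi$ is a submersion, so these variations produce every first-order variation of the $1$-jet of $f_a$ at $y_{p-1}$. They leave $y_{p-1}$ and $D_yf_a^{p-1}$ unchanged, and $\|(D_yf_a^{p-1})^{-1}\|\le e^{Cn}$. Therefore $DF(a)$ has a right inverse of norm at most $\kappa^{-C}$. By Cauchy–Binet, one of its minors of size $d'=d+d^2$ has absolute value at least $\kappa^C$.

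*Volume.* There are at most $n^C$ such minors. For each one, freeze all but its $d'$ parameters, and cut $[-1,1]^{d'}$ into cubes of side about $\kappa^{C'}$, with $C'$ a large constant.

Suppose a cube contains a parameter in the event at which this minor is at least $\kappa^C$. Then $F$ is injective on the cube, with Jacobian at least $\kappa^C/2$. The preimage of $V$ in the cube has volume at most $2\kappa^{-C}\operatorname{Leb}(V)$. Sum over the cubes, minors and parts, and integrate over the frozen parameters. ∎

It remains to show that every periodic orbit has a gap in its scales of recurrence, at bounded depth. Let $\Theta$ be a large constant for the $C^r$ probe, and let $\Theta=n^2$ for the analytic probe. Put
$$\epsilon_j=\exp(-n\Theta^{j+1}),\qquad j\ge0.$$

For $x\in\mathrm{Fix}(f_a^n)$ and $k\in\mathbb Z/n$, put $\delta(k)=\max_i|x_{i+k}-x_i|$. This function is subadditive. By periodicity and the Lipschitz bound,
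$$\delta(k)\le e^{Cn}|x_{i+k}-x_i|\quad\text{for every }i.\tag{12}$$
Let $\Gamma_j$ be the subgroup of $\mathbb Z/n$ generated by $\{k:\delta(k)\le\epsilon_j\}$. Then $\Gamma_0\supset\Gamma_1\supset\cdots$. Each element of $\Gamma_j$ is a sum of at most $n$ generators, so $\delta\le n\epsilon_j$ on $\Gamma_j$.

**Lemma 6.** *There is $j\le2d$ with $\Gamma_j=\Gamma_{j+1}$.*

*Proof.* Suppose not, and choose $k_i\in\Gamma_{2i}\setminus\Gamma_{2i+1}$ for $0\le i\le d$. All points $x_k$ with $k\in\Gamma_0$ lie within $n\epsilon_0$ of $x_0$, so we can work in the normal chart at $x_0$. Put
$$s_i=|x_{k_i}-x_0|,\qquad v_i=(x_{k_i}-x_0)/s_i.$$
By (12), $s_i\ge e^{-Cn}\epsilon_{2i+1}$. For $k\in\Gamma_0$, represented in $[0,n)$, Taylor's formula gives
$$D_{x_0}f_a^k\,v_i=\frac{x_{k+k_i}-x_k}{s_i}+O(e^{Cn}\epsilon_0^\alpha).$$

For $0\le j\le d+1$, let $\Pi_j$ be the average of the matrices $D_{x_0}f_a^k$ over $k\in\Gamma_{2j}$. There are two cases.

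* If $i\ge j$, then $k_i\in\Gamma_{2j}$, so the average of $x_{k+k_i}-x_k$ is zero.
* If $i<j$, then each $x_{k+k_i}-x_k$ differs from $x_{k_i}-x_0$ by at most $Cn\epsilon_{2j}\le e^{Cn}\epsilon_0s_i$.

For large $\Theta$ we have $e^{Cn}\epsilon_0^\alpha=o(1)$. Therefore $\Pi_jv_i=\mathbf 1_{i<j}v_i+o(1)$, and
$$(\Pi_{j+1}-\Pi_j)v_i=\mathbf 1_{i=j}v_i+o(1)\qquad(0\le i,j\le d).$$
The $d+1$ unit vectors $v_i\in\mathbb R^d$ satisfy a relation $\sum_ic_iv_i=0$, with $\max_i|c_i|=|c_j|=1$ for some $j$. Applying $\Pi_{j+1}-\Pi_j$ gives $|v_j|=o(1)$, a contradiction. ∎

**Conclusion of the proof.** Suppose that $J_n(x)\le\epsilon_{2d+1}$ for some $x\in\mathrm{Fix}(f_a^n)$. Take $j$ from Lemma 6, and let the divisor $p$ of $n$ generate $\Gamma_j=\Gamma_{j+1}$.

If $0<k<p$, then $k\notin\Gamma_j$, so $\delta(k)>\epsilon_j$. On multiples of $p$ we have $\delta\le n\epsilon_{j+1}$. By (12), condition (10) holds with
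$$\sigma=\epsilon_j^2,\qquad\epsilon=n\epsilon_{j+1}=n\epsilon_j^\Theta.$$
By Lemma 5, this has probability at most $n\epsilon_j^{\alpha\Theta/d-2C}$ for the $C^r$ probe, and at most $n\epsilon_j^{n^2/d-2Cn}$ for the analytic probe. The constant $C$ does not depend on $\Theta$, so both bounds are at most $e^{-n}$ with our choices.

Sum over $j\le2d$ and apply the Borel–Cantelli lemma. Almost surely, for all large $n$,
$$J_n>\exp(-n\Theta^{2d+2})\quad\text{on }\mathrm{Fix}(f_a^n).$$
In particular, these compact sets consist of isolated points and are finite.

For the $C^r$ probe this lower bound is exponential, and (9) gives part 1.

For the analytic probe it reads $J_n>\exp(-n^{4d+5})$. Apply part 2 of Theorem C to $P_n=\mathrm{Fix}(f_a^n)$, along a subsequence that realises the upper growth rate and on which $\mu_n$ converges. The variational principle gives the inequality in part 2. On surfaces, the reverse inequality holds for every $C^{1+\alpha}$ diffeomorphism by Katok's theorem [Kat]. ∎
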